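\documentclass[a4paper]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,enumitem}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{proposition}[theo]{Proposition}
\newtheorem{corollary}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theo]{Definition}
\newtheorem{remark}[theo]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\BP}{\mathrm{BP}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\pf}[1]{\langle\!\langle #1\rangle\!\rangle}

\title{A Schur index in higher degrees and cycles on quadric hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $F$ be a field of characteristic zero. We attach to each class in $H^n(F,\Z/2)$ an integer which, for $n=2$, is the logarithm of the Schur index. It bounds the dimension of quadratic forms in $I^nF$ and satisfies an index reduction theorem over function fields of quadrics. Both statements are sharp in every degree. We deduce that there are quadrics of dimension of order $p^2$ with torsion in $\CH^p$, so the Chow groups of quadrics have no linear stable range.
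\end{abstract}
\maketitle

\section{Introduction}
Let $q$ be a non-degenerate quadratic form over a field $F$, and let $Q$ be the projective quadric $q=0$. Swan \cite{Swan} computed the algebraic $K$-theory of $Q$ in terms of $F$ and the even Clifford algebra $C_0(q)$. Xie \cite{Xie} did the same for Hermitian $K$-theory, where $C_0(q)$ enters with its involution. The basic numerical invariant in these descriptions is the Schur index of $C_0(q)$. It bounds $\dim q$ from below, and it does not change over the function field of a large quadric. From these two facts Merkurjev \cite{Mer} deduced that every positive even number is the $u$-invariant of a field.

For $q$ in the third power $I^3F$ of the fundamental ideal, the Clifford algebra is split and this index carries no information. The first invariant of $q$ is then a class $e_n(q)$ in $H^n(F):=H^n(F,\Z/2)$ with $n\geq 3$. We show that such a class has an index too, with the same two properties. We then use it to study the Chow groups of $Q$, which Swan's theorem leaves undetermined.

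\begin{theo}\label{theo:main}
For every $n\geq 2$ and every field $F$ of characteristic zero there is a function $r\colon H^n(F)\to\Z_{\geq0}$, the \emph{Schur rank}, with the following properties. Let $\alpha\in H^n(F)$ and $r=r(\alpha)$.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item We have $r=0$ if and only if $\alpha=0$. Non-zero symbols have rank $1$, and $r(\alpha+\beta)\leq r(\alpha)+r(\beta)$. The rank does not increase under field extensions and is unchanged by extensions of odd degree.
\item If $n=2$, then $2^r$ is the Schur index of $\alpha$.
\item If $q\in I^nF$ and $e_n(q)=\alpha\neq0$, then
\[\dim q\geq 2^{n-1}(r+1).\]
\item Let $\varphi$ be a quadratic form and let $0\leq k\leq r$. Then
\[\dim\varphi>2^{n-1}(k+1)\quad\Longrightarrow\quad r(\alpha_{F(\varphi)})\geq k.\]
If $\varphi\in I^{n+1}F$ and $\dim\varphi>2$, then $r(\alpha_{F(\varphi)})=r$.
\item Over the rational function field $F(t)$ we have $r\big((t)\cup\alpha\big)\geq r$.
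\end{enumerate}
Moreover, if $q\in I^nF$ and $e_n(q)=\alpha\neq0$, the following hold.
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item Each of the numbers $2^{n-1}(j+1)$, $1\leq j\leq r$, is the dimension of the anisotropic part of $q$ over some field in its generic splitting tower.
\item There is an extension $K/F$ with $r(\alpha_K)=r$, $I^{n+1}K=0$ and $u(K)=2^{n-1}(r+1)$.
\end{enumerate}
\end{theo}

The bounds in (iii) and (iv) are attained for all $n\geq2$ and $r\geq1$; see Remark \ref{rmk:sharp}.

\begin{theo}\label{theo:chow}
Let $s\geq1$.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item Let $F$ have characteristic zero, and let $q\in I^{s+2}F$ with $r=r(e_{s+2}(q))\geq 1$. Then $\CH^p(Q)$ has non-zero torsion for some $p\leq \frac12\dim q-1-r(2^s-1)$.
\item For every $r\geq1$ there is an anisotropic form $q$ of dimension $2^{s+1}(r+1)$, over a purely transcendental extension of $\mathbb{C}$, such that $\CH^{2^s+r-1}(Q)$ has non-zero torsion.
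\end{enumerate}
In particular, for every $p\geq2$ there is a form $q$ with $\dim q\geq\frac49(p+2)^2$ such that $\CH^p(Q)$ has non-zero torsion.
\end{theo}

Karpenko's stabilization conjecture \cite{Kar91} asserts that $\CH^p(Q)$ is torsion-free once $\dim q$ is large with respect to $p$. He showed that $\dim q>8$ suffices for $p=2$ and that $\dim q>12$ suffices for $p=3$ \cite{Kar90,Kar95}. Rost's computation for Pfister quadrics \cite{Rost} gives torsion with $\dim q=4p$. All of this points to the bound $4p$. Theorem \ref{theo:chow} shows that no linear bound holds. The first example beyond $4p$ has $p=5$ and $\dim q=24$. We prove no upper bound for the stable range, and we do not know whether its true order of growth is quadratic.

Several special cases of Theorem \ref{theo:main} are known. For $n=2$, parts (iv), (a) and (b) come from Merkurjev's index reduction theorem \cite{Mer}. Part (iii) is contained in the Arason--Pfister Hauptsatz for $r=1$ and in Vishik's gap theorem for $r=2$; see \cite{EKM}. The case $k=1$ of (iv) is the injectivity theorem of Orlov, Vishik and Voevodsky \cite{OVV}. We have not found the general statements for $n\geq3$ in the literature.

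The closest work in method uses algebraic cobordism and Morava $K$-theory of quadrics. Vishik and Yagita \cite{VY} computed the cobordism of Pfister quadrics. Sechin and Semenov \cite{SS} showed that Morava motives detect membership in $I^n$, and that forms in $I^{s+2}$ have no Chow torsion in codimension below $2^s$. Lavrenov and Sechin \cite{LS} proved that function fields of large quadrics create no new rational classes in Morava $K$-theory. Morava $K$-theory sees whether our rank vanishes. The rank itself is an order of divisibility by $v_{n-2}$ in Brown--Peterson cohomology. The key step is that multiplication by a generic binary form turns divisibility by $v_s^r$ into divisibility by $v_{s+1}^r$. This is modelled on the shift of chromatic height under the $\Z/2$-Tate construction \cite{AMS}. Pairing a cycle with plane sections of a quadric, as in Proposition \ref{prop:function}, is also the starting point of \cite{Vis}.

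\smallskip
\noindent\textbf{Convention}. All fields have characteristic zero, because we use algebraic cobordism. All quadratic forms are non-degenerate, and $q\in I^nF$ means that the Witt class of $q$ lies in $I^nF$.

\section{Setup}
\subsection{Quadratic forms}
Our reference is \cite{EKM}. We write $\pf{a_1,\dots,a_n}=\bigotimes_i\langle1,-a_i\rangle$. Scalar multiples of these Pfister forms generate $I^nF$ additively. We use two results of Voevodsky and Orlov--Vishik--Voevodsky \cite{Voe,OVV}.
\begin{enumerate}[label=(Q\arabic*)]
\item Sending $\pf{a_1,\dots,a_n}$ to $(a_1)\cup\dots\cup(a_n)$ defines an isomorphism $e_n\colon I^nF/I^{n+1}F\to H^n(F)$.
\item If $q\in I^nF$ and $e_n(q)\neq0$, then over some extension of $F$ the form $q$ is Witt equivalent to a scalar multiple of an anisotropic $n$-fold Pfister form.
\end{enumerate}

\subsection{Brown--Peterson cohomology}
Let $\Lambda=\Z_{(2)}[v_1,v_2,\dots]$, with $\deg v_j=1-2^j$, carry the universal $2$-typical formal group law $+_{\Lambda}$ \cite[Appendix A2]{Rav}. Put
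\[v_0=2,\qquad \fp_s=(v_0,\dots,v_{s-1}),\qquad \Lambda_s=\Lambda/\fp_s ,\]
so that $\Lambda_0=\Lambda$. Each $\Lambda_s$ is a domain, and $\Lambda_s/(v_s)=\Lambda_{s+1}$. For $a\in\Lambda$, let $\ord_s(a)\in\Z_{\geq0}\cup\{\infty\}$ be the $v_s$-adic order of the image of $a$ in $\Lambda_s$. The $2$-series $[2](z)=z+_\Lambda z$ satisfies
\begin{equation}\label{eq:two}
[2](z)\equiv v_sz^{2^s}\mod(\fp_s,z^{2^s+1})\qquad(s\geq0).
\end{equation}

For a smooth quasi-projective variety $X$, let $\BP^*(X)=\Omega^*(X)\otimes_{\mathbb L}\Lambda$, where $\Omega^*$ is algebraic cobordism and $\mathbb L$ is the Lazard ring. We use the following facts from \cite{LM}.
\begin{enumerate}[label=(B\arabic*)]
\item $\BP^*$ is an oriented cohomology theory with formal group law $+_\Lambda$, and it has a right exact localization sequence. Its value on any field is $\Lambda$.
\item The $\Lambda$-module $\BP^*(X)$ is generated by the classes of resolutions of the closed subvarieties of $X$. In particular, restriction to the generic fibre of a smooth morphism is surjective.
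\item $\BP^*(X)/\Lambda^{<0}\BP^*(X)=\CH^*(X)\otimes\Z_{(2)}$.
\end{enumerate}
A bar denotes base change to an algebraic closure, and $\int$ denotes push-forward to the point.

\subsection{Split quadrics}
Let $Y$ be a smooth quadric of dimension $d$. Let $h=c_1(\OO(1))$, and let $l_i$ be the class of an $i$-dimensional linear subspace of $\bar Y$. Since $\bar Y$ is cellular, $\BP^*(\bar Y)$ is a free $\Lambda$-module with basis
\[h^i,\ l_i\qquad(0\leq i\leq\lfloor d/2\rfloor),\]
and $hl_i=l_{i-1}$, where $l_{-1}=0$. The special orthogonal group acts trivially on $\BP^*(\bar Y)$. For $d>0$ this follows from homotopy invariance, since the group is generated by its root subgroups. Hence $l_i$ does not depend on the subspace if $i<d/2$, and $l_{d/2}$ depends only on its family. For even $d$, a reflection fixes every basis element except $l_{d/2}$ and exchanges the two families.

\section{The ideal of a quadratic form}
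\subsection{Definition and orthogonal sums}
Let $q\in I^2F$ be a form on a vector space $V$ of dimension $2m>0$. Choose maximal isotropic subspaces $U,U'\subset\bar V$ with $\dim(U\cap U')=m-1$. They belong to different families. Put
\[\delta=[\PP U]-[\PP U']\in\BP^{m-1}(\bar Q),\qquad \theta(x)=\int x\,\delta\quad\text{for }x\in\BP^*(\bar Q).\]
Up to sign, $\delta$ and $\theta$ do not depend on the choices. We have $h\delta=0$ and $\int\delta=0$. Thus $\theta$ vanishes on all $h^i$ and on $l_i$ for $i<m-1$. The value $\theta(l_{m-1})$ has degree zero, so it can be computed in the Chow ring, where it is $\pm1$. Therefore $\theta$ is, up to sign, the coefficient of $l_{m-1}$.

\begin{definition}
The \emph{ideal of $q$} is the graded ideal
\[J(q)=\{\theta(\bar x): x\in\BP^*(Q)\}\subset\Lambda.\]
For the zero form we put $J(0)=\Lambda$.
\end{definition}

The ideal depends only on the similarity class of $q$, it equals $\Lambda$ for hyperbolic forms, and $J(q)\subset J(q_K)$ for every extension $K/F$.

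\begin{lemma}\label{lem:anti}
Let $\mu\colon\BP^*(\bar Q)\to\Lambda$ be a $\Lambda$-linear map that changes sign under a reflection. Then $\mu=\pm\mu(l_{m-1})\,\theta$.
\end{lemma}
\begin{proof}
The reflection fixes the other basis elements and $\Lambda$ is torsion-free, so $\mu$ vanishes on them.
\end{proof}

\begin{proposition}\label{prop:sum}
Let $q,q'\in I^2F$.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item $J(q)J(q')\subset J(q\perp q')$.
\item $J(q)$ depends only on the Witt class of $q$.
\item $[L:F]\,J(q_L)\subset J(q)$ for every finite extension $L/F$.
\end{enumerate}
\end{proposition}
\begin{proof}
We may assume that both forms have positive dimension. Let $Q'$ and $Q''$ be the quadrics of $q'$ and $q\perp q'$, with functionals $\theta'$ and $\theta''$. Consider the join
\[Q\times Q'\xleftarrow{\ \rho\ }\PP\big(\OO(-1,0)\oplus\OO(0,-1)\big)\xrightarrow{\ f\ }Q'',\]
and put $x*y=f_*\rho^*(x\times y)$.

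(i) Over $\bar F$, the bilinear map $(x,y)\mapsto\theta''(x*y)$ changes sign under a reflection of $q$ and under a reflection of $q'$. If $x$ and $y$ are classes of maximal linear subspaces, its value has degree zero. In the Chow ring $x*y$ is then the class of a maximal linear subspace, so this value is $\pm1$. Lemma \ref{lem:anti} gives $\theta''(x*y)=\pm\theta(x)\theta'(y)$.

(ii) Let $q'$ be a hyperbolic plane. By (i), $J(q)\subset J(q\perp q')$. Restrict the join to one of the two rational points of $Q'$, and consider the map $\rho_*f^*\colon\BP^*(Q'')\to\BP^*(Q)$. Over $\bar F$, the functional $\theta\rho_*f^*$ changes sign under a reflection of $q$. It is given by pairing with $f_*\rho^*\delta$, and in the Chow ring this class is the difference of the two families of $\bar Q''$. Lemma \ref{lem:anti} gives $\theta\rho_*f^*=\pm\theta''$. Hence $J(q\perp q')\subset J(q)$.

(iii) Over $\bar F$, the push-forward of a class along $Q_L\to Q$ is the sum of its $[L:F]$ conjugates. The discriminant of $q$ is trivial, so the Galois group preserves the two families. Thus $\theta$ takes the same value on all conjugates.
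\end{proof}

\subsection{Function fields of quadrics}
\begin{proposition}\label{prop:function}
Let $q\in I^2F$. Let $Y$ be the quadric of a form $\varphi$, with $d=\dim Y\geq1$, and let $a\in J(q_{F(Y)})$.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item There is a polynomial $a(z)\in\Lambda[z]$ with $a(0)=a$ such that the coefficient of $z^j$ in $a(z)\,[2](z)/z$ lies in $J(q)$ for all $j<d/2$.
\item If $\varphi\in I^2F$, then $a\,J(\varphi)\subset J(q)$.
\end{enumerate}
\end{proposition}
\begin{proof}
By (B2), choose $x\in\BP^*(Q\times Y)$ whose restriction to $Q_{F(Y)}$ has value $a$ under $\theta$. Write
\[\xi:=\pr_{2*}(\bar x\cdot\pr_1^*\delta)=\sum_i a_ih^i+\sum_i b_il_i\in\BP^*(\bar Y).\]
Restriction to the generic point of $\bar Y$ gives $a_0=a$. For $y\in\BP^*(Y)$, the projection formula gives
\begin{equation}\label{eq:pair}
\int\xi\,\bar y=\theta\big(\overline{\pr_{1*}(x\cdot\pr_2^*y)}\big)\in J(q).
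\end{equation}

(i) Take $y=h^{d-j}$ with $0\leq j<d/2$. Then $l_i\bar y=0$ for all $i$. Hence $\sum_{i\leq j}a_i[Y_{j-i}]\in J(q)$, where $[Y_k]\in\Lambda$ is the class of a smooth quadric of dimension $k$. Since $[Y_k]=\int_{\PP^{k+1}}[2](h)$, we have
\[\sum_{k\geq0}[Y_k]z^k=\frac{[2](z)}{z}\cdot\sum_{k\geq0}[\PP^k]z^k .\]
The last factor is a unit of $\Lambda[[z]]$. So $a(z)=\sum a_iz^i$ has the required property.

(ii) Let $c\in J(\varphi)$. There is a class on $Y$ whose base change has coefficient $c$ at $l_{d/2}$. Subtract a polynomial in $h$ to remove the other terms $h^i$, and multiply by $h^{d/2}$. This gives $y\in\BP^*(Y)$ with $\bar y=c\,l_0$. Now \eqref{eq:pair} reads $ac\in J(q)$.
\end{proof}

The next statement can also be read off from \cite{VY}.

\begin{corollary}\label{cor:pfister}
Let $\pi$ be an $(s+2)$-fold Pfister form, $s\geq0$. Then $\fp_{s+1}\subset J(\pi)$, with equality if $\pi$ is anisotropic.
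\end{corollary}
\begin{proof}
Here $m=2^{s+1}$. The form $\pi$ is hyperbolic over its own function field. So Proposition \ref{prop:function}(i) applies with $Y=Q$ and $a=1$. As $a(z)$ is a unit of $\Lambda[[z]]$, the coefficient of $z^j$ in $[2](z)/z$ lies in $J(\pi)$ for $j<2^{s+1}-1$. By \eqref{eq:two} and induction, $v_0,\dots,v_s\in J(\pi)$.

Suppose that $\pi$ is anisotropic. By (B2) and $\theta(1)=0$, the ideal $J(\pi)$ is generated by elements $\theta(\bar x)$ with $x\in\BP^p(Q)$ and $p\geq1$. Such an element has degree $p-m+1>\deg v_{s+1}$. If this degree is not zero, the element lies in $(v_1,\dots,v_s)$. If it is zero, then $\theta(\bar x)$ is congruent modulo $2$ to the degree of the zero-cycle $xh^{m-1}$. This degree is even by Springer's theorem.
\end{proof}

\subsection{Multiplication by a generic binary form}
\begin{proposition}\label{prop:binary}
Let $q\in I^2F$ have dimension $2m>0$, and let $\tilde q=\pf{t}\otimes q$ over $F(t)$. For every $a\in J(\tilde q)$ we have, in $\Lambda[[z]]$,
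\[az^m\in J(q)[z]+\big(z^{m+1},[2](z)\big).\]
\end{proposition}
\begin{proof}
Let $B$ be the complement of the zero section in the line bundle $\OO(-2)$ over $\PP^m$. Let $L$ be the pull-back of $\OO(-1)$ to $B$, and put $z=c_1(L)$. The projective bundle formula and the localization sequence give
\begin{equation}\label{eq:bmu}
\BP^*(X\times B)=\BP^*(X)[z]/\big(z^{m+1},[2](z)\big)
\end{equation}
for every smooth $X$.

The bundle $L^{\otimes2}$ is canonically trivial. So $(v,w)\mapsto q(v)-q(w)$ is a non-degenerate quadratic form on the vector bundle $V\oplus(V\otimes L)$ over $B$. Let $\varpi\colon\tilde Q\to B$ be its quadric bundle. The field $F(B)$ is purely transcendental over $F(t)$, where $t$ is a fibre coordinate of $\OO(-2)$. The generic fibre of $\varpi$ is the quadric of $\tilde q_{F(B)}$. The summand $V$ gives a closed embedding $i\colon Q\times B\to\tilde Q$.

Over $\bar F$, consider the two smooth subvarieties
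\[P=\PP\big(U\oplus(U\otimes L)\big),\qquad P'=\PP\big(U'\oplus(U\otimes L)\big)\]
of $\tilde Q$, and put $\tilde\delta=[P]-[P']$. On the geometric generic fibre, $\tilde\delta$ is the class $\delta$ of $\tilde q$. We claim that
\begin{equation}\label{eq:key}
i_*(\delta\times1)=z^m\,\tilde\delta .
\end{equation}

The subvariety $\PP U\times B$ of $P$ is the zero locus of the transversal section of $U\otimes L\otimes\OO(1)$ given by the second projection. The same holds for $\PP U'\times B$ in $P'$. Hence $i_*(\delta\times1)=(z+_\Lambda h)^m\tilde\delta$. Next, choose a linear form on $\bar V$ that vanishes on $U\cap U'$ but neither on $U$ nor on $U'$. It gives a section of $\OO(1)$ which cuts $P$ and $P'$ transversally in the same subvariety. Hence $h\tilde\delta=0$, and \eqref{eq:key} follows.

Since $a\in J(\tilde q_{F(B)})$, fact (B2) gives $x\in\BP^*(\tilde Q)$ whose restriction to the generic fibre has value $a$ under $\theta$. Then $\varpi_*(\bar x\tilde\delta)\in\BP^*(\bar B)$ is a polynomial in $z$ with constant term $a$. By \eqref{eq:bmu} we can write $i^*x=\sum x_jz^j$ with $x_j\in\BP^*(Q)$. Using $z^{m+1}=0$, equation \eqref{eq:key} and the projection formula, we get
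\[az^m=\varpi_*\big(\bar x\,z^m\tilde\delta\big)=\varpi_*i_*\big(i^*\bar x\cdot(\delta\times1)\big)=\sum_j\theta(\bar x_j)z^j\]
in $\BP^*(\bar B)=\Lambda[z]/(z^{m+1},[2](z))$.
\end{proof}

\subsection{The Clifford algebra}
\begin{proposition}\label{prop:clifford}
Let $q\in I^2F$, and let $2^c$ be the Schur index of $e_2(q)$. Then $J(q)\subset2^c\Lambda$.
\end{proposition}
\begin{proof}
We may assume $m\geq2$. Consider the functional
\[\theta_K(E)=\chi\big(\bar Q,\ E\cdot([\OO_{\PP U}]-[\OO_{\PP U'}])\big)\]
on $K_0(\bar Q)$. By Swan's theorem \cite{Swan}, $K_0(Q)$ is generated by the line bundles $\OO(j)$ and the bundles $\mathscr U\otimes_{C_0(q)}M$. Here $\mathscr U$ is the Swan bundle and $M$ is a simple $C_0(q)$-module. The functional $\theta_K$ vanishes on $\OO(j)$. The algebra $C_0(q)$ is a product of two central simple algebras of class $e_2(q)$, so $\bar M$ is a sum of $2^c$ isomorphic modules. Therefore $\theta_K$ is divisible by $2^c$ on the image of $K_0(Q)$.

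Let $f\colon Z\to Q$ be a morphism from a smooth projective variety. By Kleiman's transversality theorem, we may assume that $\bar f$ is transversal to $\PP U$ and $\PP U'$. Let $Z_1$ and $Z_1'$ be their preimages. Then $\theta[\bar f]$ is the image in $\Lambda$ of $[Z_1]-[Z_1']\in\mathbb L$. The tangent bundles of $Z_1$ and $Z_1'$ have as classes the restrictions of the single element
\[\eta=[T_Z]-f^*\big([T_Q]-m[\OO(1)]+[\OO]\big)\in K_0(Z).\]
For any integral polynomial $\Pi$ in the $\lambda$-operations, it follows that
\[\chi\big(Z_1,\Pi(T_{Z_1})\big)-\chi\big(Z_1',\Pi(T_{Z_1'})\big)=\theta_K\big(\overline{f_*\Pi(\eta)}\big)\in2^c\Z .\]
These are the $K$-theory characteristic numbers of $[Z_1]-[Z_1']$. The Hattori--Stong theorem \cite{Hat,Sto} states that such numbers embed each graded piece of $\mathbb L$ as a direct summand of a free abelian group. Hence $[Z_1]-[Z_1']\in2^c\mathbb L$, and we conclude by (B2).
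\end{proof}

\section{Proof of Theorem \ref{theo:main}}
Throughout this section $n=s+2$ with $s\geq0$. The proof is arranged as follows.
\begin{enumerate}
\item Parts (i) and (ii) are proved in Section \ref{sub:def}.
\item Parts (iii) and (v) are proved together in Section \ref{sub:dim}.
\item Part (iv) is proved in Section \ref{sub:red}.
\item Parts (a) and (b) are deduced in Section \ref{sub:tower}.
\end{enumerate}

\subsection{The Schur rank}\label{sub:def}
\begin{definition}
For $q\in I^{s+2}F$, put $r(q)=\min\{\ord_s(a):a\in J(q)\}$.
\end{definition}

By Proposition \ref{prop:sum}, $r(q)$ depends only on the Witt class of $q$, and $r(q\perp q')\leq r(q)+r(q')$. Also $r(-q)=r(q)$. If $q$ is Witt equivalent to a sum of $k$ scalar multiples of $n$-fold Pfister forms, then Corollary \ref{cor:pfister} gives
\begin{equation}\label{eq:power}
v_s^k\in J(q).
\end{equation}
So $r(q)$ is finite. If $q\in I^{n+1}F$, the same argument puts a power of $v_{s+1}$ in $J(q)$, and $\ord_s(v_{s+1})=0$. Thus $r$ vanishes on $I^{n+1}F$. By subadditivity and (Q1), $r(q)$ depends only on $\alpha=e_n(q)$. We denote it by $r(\alpha)$.

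\begin{proof}[Proof of \textnormal{(i)}]
Subadditivity was just shown. The statements on field extensions follow from $J(q)\subset J(q_K)$ and Proposition \ref{prop:sum}(iii). A non-zero symbol has rank $1$ by Corollary \ref{cor:pfister}. By (Q2), every non-zero class becomes a non-zero symbol over some extension, so its rank is at least $1$.
\end{proof}

\begin{proof}[Proof of \textnormal{(ii)}]
Here $s=0$, and $\ord_0$ is the $2$-adic order. Let $\alpha=e_2(q)$ have index $2^c$. Proposition \ref{prop:clifford} gives $r(\alpha)\geq c$. Choose a splitting field $L$ of $\alpha$ of degree $2^c$. Then $r(\alpha_L)=0$, and Proposition \ref{prop:sum}(iii) gives $r(\alpha)\leq c$.
\end{proof}

\subsection{The dimension bound}\label{sub:dim}
\begin{proof}[Proof of \textnormal{(iii)} and \textnormal{(v)}]
We may assume $r\geq1$. Let $q\in I^nF$ be a form of dimension $2m$ with $e_n(q)=\alpha$. The form $\tilde q=\pf{t}\otimes q$ lies in $I^{n+1}F(t)$ and has class $(t)\cup\alpha$. Its rank is finite, so $J(\tilde q)$ contains elements with non-zero image in $\Lambda_{s+1}$.

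Let $a$ be any such element. The image of $J(q)$ in $\Lambda_s$ lies in $(v_s^r)$. By Proposition \ref{prop:binary},
\[az^m\in\big(v_s^r,\ z^{m+1},\ [2](z)\big)\subset\Lambda_s[[z]].\]
Lemma \ref{lem:series}(ii) now gives $m\geq2^s(r+1)$ and $\ord_{s+1}(a)\geq r$. The first inequality is (iii). The second, being valid for every such $a$, is (v).
\end{proof}

\subsection{Index reduction}\label{sub:red}
\begin{proof}[Proof of \textnormal{(iv)}]
Choose $q\in I^nF$ with $e_n(q)=\alpha$, and let $a\in J(q_{F(\varphi)})$. Put $d=\dim\varphi-2$.

If $\dim\varphi>2^{s+1}(k+1)$, then $d/2>2^s(k+1)-1$. The image of $J(q)$ in $\Lambda_s$ lies in $(v_s^k)$. So Proposition \ref{prop:function}(i) gives a polynomial $a(z)$ with $a(0)=a$ and
\[a(z)\,[2](z)/z\in\big(v_s^k,\ z^{2^s(k+1)}\big)\subset\Lambda_s[[z]].\]
Lemma \ref{lem:series}(i) shows that $\ord_s(a)\geq k$.

If $\varphi\in I^{n+1}F$, then $J(\varphi)$ contains an element $c$ with $\ord_s(c)=0$. By Proposition \ref{prop:function}(ii), $ac\in J(q)$. Hence $\ord_s(a)\geq r$.
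\end{proof}

\subsection{Splitting towers}\label{sub:tower}
\begin{proof}[Proof of \textnormal{(a)}]
Let $F=K_0\subset K_1\subset\cdots$ be the generic splitting tower. Thus $K_{i+1}=K_i(q_i)$, where $q_i$ is the anisotropic part of $q_{K_i}$. The ranks $r_i=r(\alpha_{K_i})$ form a non-increasing sequence from $r$ to $0$.

Suppose $r_i\geq1$. By (iii), $\dim q_i\geq2^{n-1}(r_i+1)$. Part (iv) with $k=r_i-1$ gives $r_{i+1}\geq r_i-1$. Part (iv) with $k=r_i$ shows that $r_{i+1}=r_i$ unless $\dim q_i=2^{n-1}(r_i+1)$. So for each $j$ with $1\leq j\leq r$ there is an $i$ with $r_i=j$ and $r_{i+1}=j-1$. For this $i$ we have $\dim q_i=2^{n-1}(j+1)$.
\end{proof}

\begin{proof}[Proof of \textnormal{(b)}]
We follow Merkurjev's construction \cite{Mer}. Put $u=2^{n-1}(r+1)$ and $F_0=F$. Let $F_{i+1}$ be the free compositum of the function fields of all forms over $F_i$ of dimension greater than $u$ and of all $(n+1)$-fold Pfister forms over $F_i$. The field $K=\bigcup F_i$ satisfies $u(K)\leq u$ and $I^{n+1}K=0$.

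By (B2), each element of $J(q_K)$ already occurs over a subfield obtained from $F$ by finitely many function field extensions of these two kinds. Hence $r(\alpha_K)=r$ by (iv). By (iii), the anisotropic part of $q_K$ has dimension at least $u$.
\end{proof}

\section{Proof of Theorem \ref{theo:chow}}
\subsection{Torsion cycles}
The following is a more precise form of part (i).

\begin{proposition}\label{prop:torsion}
Let $s\geq1$, and let $q\in I^{s+2}F$ have dimension $2m$ and rank $r\geq1$. Then $\CH^p(Q)$ has non-zero torsion for some $p\leq m-1-r(2^s-1)$. If $v_s^r\in J(q)$, one can take $p=m-1-r(2^s-1)$.
\end{proposition}
\begin{proof}
Write $J=J(q)$. Among the homogeneous elements of $J$ with non-zero image in $\Lambda_s$, choose one of maximal degree, say $a$. By maximality, $a\notin\Lambda^{<0}J$. The image of $a$ in $\Lambda_s$ is a non-zero multiple of $v_s^r$. Hence $\deg a\leq-r(2^s-1)<0$, and the first inequality is an equality if $v_s^r\in J$.

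Put $p=m-1+\deg a$. By (B3), the functional $\theta$ induces a surjection
\[\CH^p(Q)\otimes\Z_{(2)}\longrightarrow\big(J/\Lambda^{<0}J\big)^{\deg a}\neq0 ,\]
and this surjection kills $h^p$. So $\CH^p(Q)\otimes\Z_{(2)}$ is not generated by $h^p$. Since $p<m-1$, we have $\CH^p(\bar Q)=\Z h^p$. Therefore the restriction $\CH^p(Q)\to\CH^p(\bar Q)$ has a non-zero kernel. This kernel is torsion by the transfer argument.
\end{proof}

\subsection{Examples}
Let $r\geq1$ and $F_0=\mathbb C(a_1,b_1,\dots,a_r,b_r)$. Put $\phi_1=\pf{a_1,b_1}$. Given $\phi_i$ with $i<r$, choose a non-zero value $c_i$ of $\phi_i$. The form $\phi_i\perp-c_i\pf{a_{i+1},b_{i+1}}$ is isotropic, and we let $\phi_{i+1}$ be the complement of a hyperbolic plane in it.

The form $\phi_r$ has dimension $2r+2$ and is Witt equivalent to a sum of $r$ scalar multiples of $2$-fold Pfister forms. Its class $e_2(\phi_r)$ is that of the tensor product of the quaternion algebras $(a_i,b_i)$. This product is a division algebra, so it has index $2^r$. For $s\geq0$, put
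\[q_{s,r}=\pf{t_1,\dots,t_s}\otimes\phi_r\quad\text{over }F_0(t_1,\dots,t_s).\]

\begin{proof}[Proof of Theorem \ref{theo:chow}\textnormal{(ii)}]
The form $q_{s,r}$ lies in $I^{s+2}$ and has dimension $2^{s+1}(r+1)$. By Theorem \ref{theo:main}(ii) and $s$ applications of Theorem \ref{theo:main}(v), its rank is at least $r$. By \eqref{eq:power} we have $v_s^r\in J(q_{s,r})$, so the rank is exactly $r$. Theorem \ref{theo:main}(iii) shows that $q_{s,r}$ is anisotropic. For $s\geq1$, Proposition \ref{prop:torsion} gives torsion in codimension
\[2^s(r+1)-1-r(2^s-1)=2^s+r-1 .\]

Finally, let $p\geq2$. Choose $s$ with $\frac13(p+2)\leq2^s\leq\frac23(p+2)$, and put $r=p+1-2^s$. Then $s\geq1$ and $r\geq1$. The quadric of $q_{s,r}$ has torsion in codimension $p$, and
\[\dim q_{s,r}=2\cdot2^s\,(p+2-2^s)\geq\tfrac49(p+2)^2 .\qedhere\]
\end{proof}

\begin{remark}\label{rmk:sharp}
For $n=s+2$, the form $q_{s,r}$ attains the bound in Theorem \ref{theo:main}(iii). Over its own function field it is isotropic, so its rank drops there by the same bound. Thus the inequality in Theorem \ref{theo:main}(iv) cannot be weakened.
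\end{remark}

\begin{remark}
For $s=1$ the examples have $\dim q=4p$, and they attain Karpenko's bounds for $p=2$ and $p=3$. For $s=r=2$, the product of a generic $2$-fold Pfister form and an Albert form has dimension $24$ and gives torsion in $\CH^5$. For $s\geq1$ the Clifford algebra of $q_{s,r}$ is split. By Swan's theorem, the $K$-groups of these quadrics are the same as those of a split quadric.
\end{remark}

\appendix
\section{A lemma on the $2$-series}
\begin{lemma}\label{lem:series}
Let $s\geq0$ and $e=2^s$. All ideals below are ideals of $\Lambda_s[[z]]$.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item Let $k\geq0$ and $a(z)\in\Lambda_s[[z]]$. If $a(z)[2](z)/z\in(v_s^k,z^{e(k+1)})$, then $v_s^k$ divides $a(0)$.
\item Let $r\geq1$, and let $a\in\Lambda_s$ have non-zero image in $\Lambda_{s+1}$. Suppose that $az^m\in(v_s^r,z^{m+1},[2](z))$. Then $m\geq e(r+1)$, and $v_{s+1}^r$ divides the image of $a$ in $\Lambda_{s+1}$.
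\end{enumerate}
\end{lemma}
\begin{proof}
Write $v=v_s$. By \eqref{eq:two} for $s$ and for $s+1$, we have in $\Lambda_s[[z]]$
\[[2](z)=z^eg,\qquad g=v\,u+z^eg',\qquad u(0)=1,\quad g'(0)=v_{s+1}.\]
Put $S=\Lambda_s[[z]]/(g)$. Then $S/zS=\Lambda_{s+1}$ is a domain. The element $z$ is not a zero divisor of $S$. Indeed, if $zf=gc$, then $vc(0)=0$, so $z$ divides $c$ and $g$ divides $f$. In $S$ we have
\[v=z^ew,\qquad w=-g'u^{-1},\]
and $w$ maps to $v_{s+1}$ in $S/zS$.

(i) Dividing the hypothesis by $z^{e-1}$ gives
\[a(z)\,g=v^kb+z^{ek+1}c\]
for some $b,c\in\Lambda_s[[z]]$. In $S$ this becomes $z^{ek}(w^kb+zc)=0$. Cancel $z^{ek}$ and reduce modulo $z$. We get $v_{s+1}^kb(0)=0$ in $\Lambda_{s+1}$, so $v$ divides $b(0)$. Setting $z=0$ in the displayed equation gives $a(0)v=v^kb(0)$. Hence $v^k$ divides $a(0)$.

(ii) Write
\[z^m(a+zc_1)=v^rb+z^egc_2 .\]
If $m<e$, reduction modulo $(v,z^{m+1})$ shows that $v$ divides $a$, contrary to the hypothesis. So $m\geq e$. Then $z^e$ divides $b$, say $b=z^eb_1$. Dividing by $z^e$ and passing to $S$, we obtain
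\[z^{m-e}(a+zc_1)=z^{er}w^rb_1 .\]
If $er>m-e$, cancelling $z^{m-e}$ shows that $a$ vanishes in $S/zS$, which is false. So $N=m-e(r+1)\geq0$, and $z^N(a+zc_1)=w^rb_1$. The ring $S/zS$ is a domain in which $w$ is non-zero, and $z$ is not a zero divisor of $S$. It follows that $b_1=z^Nb_2$ for some $b_2\in S$. Thus $a+zc_1=w^rb_2$, and reduction modulo $z$ proves the last assertion.
\end{proof}

\end{document}
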